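\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pn}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\OO{\mathcal O}
\newcommand\BB{\mathcal B}
\newcommand\GG{\mathcal G}
\newcommand\bG{\mathbf G}
\newcommand\bH{\mathbf H}
\newcommand\inv{^{-1}}
\newcommand\tsemi{_{\mathrm{ts}}}
\newcommand\tunip{_{\mathrm{tu}}}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\Lie{Lie}

\begin{document}
\begin{abstract}
The character of an irreducible representation of a reductive $p$-adic group is usually unbounded near singular elements. We prove that, once its values are given the $p$-adic topology, it extends continuously to the whole group. There is no restriction on the group, the characteristic, or $p$. We deduce a Brauer congruence along the topological Jordan decomposition, a limit formula for formal degrees, and the absence of zeros of discrete-series characters near the identity.
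\end{abstract}

\title{$p$-adic continuity of Harish-Chandra characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E35, 22E50. Secondary 20G25.}
\maketitle
\addtocounter{section}{-1}

\section{Introduction}

Let $G$ be the group of rational points of a connected reductive group over a non-Archimedean local field $F$, whose residue field has characteristic $p$ and cardinality $q$. In \cite{hc:submersion}, Harish-Chandra shows that the character of an irreducible smooth representation $(\pi, V)$ of $G$ is given on the regular semisimple set by a locally constant function $\Theta_\pi$ (see \cite{ms:characters} for a proof in every characteristic). At singular elements, this function is not defined. If $F$ has characteristic $0$, then its growth near them is described by the local character expansion (see \cite{howe} and Theorem 16.2 of \cite{hc:queens}). For supercuspidal $\pi$, the constant term of the expansion at the identity is proportional to the formal degree (see \S22 of \emph{loc.\ cit.}, and \cite{rogawski}).

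Much less is known near singular elements when $F$ has characteristic $p$. The expansions of DeBacker \cite{debacker} and Adler--Korman \cite{adler-korman} require hypotheses on $p$, as does Tsai's recent proof of local integrability \cite{tsai}. For cuspidal representations of $\mathrm{GL}_n$, local integrability is proven for all $p$ in \cite{aagks}.

In \cite{spice}, Spice studies the topological Jordan decomposition $\gamma = \gamma\tsemi\gamma\tunip$ of a compact element into an element of finite, prime-to-$p$ order and a topologically unipotent one. This decomposition and its refinements underlie the formulas for tame supercuspidal characters in \cite{debacker-reeder} and \cite{adler-spice}. For a finite group, it also says something about \emph{every} character $\chi$: Brauer's congruence states that $\chi(\gamma) \equiv \chi(\gamma\tsemi)$ modulo a prime above $p$. For $G$, the corresponding statement seems to have no meaning, since $\gamma\tsemi$ is often singular. Indeed, it is often $1$, whereas $V$ is infinite-dimensional.

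We show here that characters do have natural values at all elements. Identify $\C$ with $\C_p$. Our main result, Theorem \ref{thm:main}, states that \emph{$\Theta_\pi$ extends to a continuous function $G \to \C_p$}, for every $F$, every $G$, and every $\pi$ of finite length. It rests on a congruence between algebraic integers (Theorem \ref{thm:congruence}). Suppose that $\pi$ has a central character of finite order, and that $K_n$ is the $n$th congruence subgroup of a parahoric subgroup normalised by $\gamma$. If $\gamma$ and $\gamma' \in \gamma K_n$ are regular semisimple, then
$$
\Theta_\pi(\gamma) \equiv \Theta_\pi(\gamma') \pmod{q^{n/2 - c}}.
$$
The constant $c$ depends only on $G$ and the level of $\pi$. In contrast to results on local constancy, the congruence does not weaken as $\gamma$ approaches the singular set, and $\gamma$ and $\gamma'$ may lie in non-conjugate tori. The factor $1/2$ is best possible (Remark \ref{rem:sharp}).

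We compute the extension at all elliptic semisimple elements (Theorem \ref{thm:values}) and, in characteristic $0$, at all elements (Proposition \ref{prop:char-0}). At the remaining singular elements in characteristic $p$, we describe it only as a limit. If $\pi$ is in the discrete series and $r$ is the semisimple $F$-rank of $G$, then
$$
\Theta_\pi(1) = \lim_{n \to \infty} \dim V^{K_n} = (-1)^r\deg(\pi),
$$
where $\deg(\pi)$ is the formal degree for the absolute value of the Euler--Poincar\'e measure. Brauer's congruence now makes sense, and it holds (Corollary \ref{cor:brauer}). One consequence involves no $p$-adic topology at all: a discrete-series character has no zeros near the identity, on any torus (Corollary \ref{cor:discrete}). Finally, elliptic orbital integrals are continuous in the same sense (Theorem \ref{thm:orbital}). This gives a form, valid in every characteristic, of Rogawski's computation \cite{rogawski} of the Shalika germ of the identity.

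Like Howe \cite{howe}, we decompose representations under the Abelian groups $K_{\lceil n/2\rceil}/K_n$. In place of the homogeneity of nilpotent orbital integrals, we use only that scalars close to $1$ permute the characters of such a group with large orbits. The resolutions of Schneider--Stuhler \cite{schneider-stuhler}, in the finite form due to Meyer--Solleveld \cite{ms:resolutions}, carry the resulting divisibility over to $\pi$. The closest earlier $p$-adic convergence results that we know concern dimensions: see \cite{kionke} for Betti numbers in pro-$p$ towers, and \cite{gjk} for representation zeta functions. An exponent $1/2$ of similar origin occurs in Segers's divisibility theorem for numbers of solutions of congruences \cite{segers}.

\section{Abstract groups}
\label{sec:abstract}

Let $\OO$ be a complete discrete valuation ring with uniformiser $\varpi$, whose residue field has characteristic $p$ and finite cardinality $q$. Representations are complex, except in Proposition \ref{prop:lie} and Remark \ref{rem:lie}.

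\begin{dn}
For $a, b \in \C$ and a positive real number $N$, write $a \equiv b \pmod N$ if $(a - b)/N$ is an algebraic integer. Fix a field isomorphism of $\C$ with the completed algebraic closure $\C_p$ of $\Q_p$. The resulting absolute value $|\cdot|_p$ defines the \emph{$p$-adic topology} on $\C$. All limits of complex numbers below are taken in this topology.
\end{dn}

Note that $\C$ is $p$-adically complete, and that $a \equiv b \pmod N$ implies $|a - b|_p \le |N|_p$. All of our congruences for reductive groups come from the next result.

\begin{pn}
\label{prop:clifford}
Suppose that
\begin{itemize}
\item $P$ is a group and $H$ is a subgroup of finite index,
\item $L$ is a finite Abelian normal subgroup of $P$, with an $\OO$-module structure preserved by conjugation,
\item $m \ge c \ge 1$ are integers, and $\varpi^m$ annihilates $L$,
\item $M$ is a finite-dimensional representation of $H$ on which every element acts with finite order, and
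\item for $\lambda \in \varpi^c\OO$ and $l \in L \cap H$, the element $\lambda l$ lies in $H$ and acts trivially on $M$.
\end{itemize}
Put $W = \Ind_H^P M$ and $B = \varpi^{m - 1}L$. Then, for all $\gamma \in P$,
$$
\tr(\gamma \mid W) \equiv \tr(\gamma \mid W^B) \pmod{q^{m - c}}.
$$
\end{pn}

\begin{proof}
Put $W' = \Ind_H^{LH} M$. Since $B$ is normal in $P$, the representations $W$ and $W^B$ are induced from $W'$ and $(W')^B$. By the formula for an induced character, it suffices to treat the case $P = LH$. Write $\gamma = lh$ with $l \in L$ and $h \in H$, and put $L_0 = L \cap H$.

We have $W = \C[L] \otimes_{\C[L_0]} M$. For a character $X$ of $L$, let $e_X \in \C[L]$ be its idempotent, and $M_X$ the subspace of $M$ on which $L_0$ acts by $X$. Then $v \mapsto e_X \otimes v$ is an isomorphism from $M_X$ to $e_X W$. If $h$ fixes $X$, then this isomorphism commutes with $h$. Since $\gamma$ permutes the spaces $e_X W$ in the same way as $h$ does,
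\begin{equation}
\tag{$*$}
\tr(\gamma \mid W) - \tr(\gamma \mid W^B) = \sum_X X(l)\tr(h \mid M_X),
\end{equation}
where $X$ runs over the $h$-fixed characters of $L$ that are non-trivial on $B$. Each summand is an algebraic integer.

Let $D$ be the group of $h$-fixed characters of $L$ that are trivial on both $L_0$ and $B$. Multiplying $X$ by an element of $D$ preserves the index set of ($*$) and does not change $M_X$. Since $\sum_{Y \in D} Y(l)$ is $0$ or $|D|$, the sum ($*$) is divisible by $|D|$.

If every summand vanishes, then we are done. Otherwise, choose $X$ in the index set with $M_X \ne 0$. For $\lambda \in \OO$, let $X_\lambda$ be the character $l' \mapsto X(\lambda l')$ of $L$. Then $\lambda \mapsto X_\lambda$ is a homomorphism from $\OO$ to the group of $h$-fixed characters. Its kernel is an ideal containing $\varpi^m$ but not $\varpi^{m - 1}$, hence is $\varpi^m\OO$. Let $\lambda \in \varpi^c\OO$. Then $X_\lambda$ is trivial on $B$, since $c \ge 1$. It is trivial on $L_0$, since $\lambda L_0$ is contained in $L_0$ and acts trivially on $M_X \ne 0$. Thus $D$ has a subgroup isomorphic to $\varpi^c\OO/\varpi^m\OO$, so $q^{m - c}$ divides $|D|$.
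\end{proof}

For $p$-adic Lie groups, Galois conjugation can take the place of scaling, and no hypothesis of induction is needed. The next result is not used later, but it shows how general continuity is in characteristic $0$. Its proof borrows Tate's use of the different to estimate traces \cite[\S3.1]{tate}.

\begin{pn}
\label{prop:lie}
Let $P$ be a compact $p$-adic Lie group, $K$ an open normal uniform subgroup, and $K_n = K^{p^n}$. Let $V$ be an admissible smooth representation of $P$ over a finite extension $E/\Q_p$. Then the functions $\gamma \mapsto \tr(\gamma \mid V^{K_n})$ converge uniformly on $P$.
\end{pn}

\begin{proof}
Let $n \ge 2$ and $m = \lfloor n/2\rfloor$, and let $E_m/E$ be generated by the $p^m$th roots of unity. By \cite[Chapter 4]{ddms}, $L = K_{n - m}/K_n$ is a free $\Z/p^m\Z$-module, and $p^{m - 1}L = K_{n - 1}/K_n$. Put $W = V^{K_n} \otimes_E E_m$. Then
$$
\tr(\gamma \mid V^{K_n}) - \tr(\gamma \mid V^{K_{n - 1}}) = \sum_X \tr(\gamma \mid e_X W),
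$$
where $X$ runs over the $\gamma$-fixed characters of $L$ of order $p^m$. The group $\Gal(E_m/E)$ permutes these characters freely, and permutes the summands accordingly. Hence the sum is the trace to $E$ of an integer of $E_m$. Normalise valuations so that $p$ has valuation $1$, and let $\delta$ be the valuation of the different of $E/\Q_p$. By transitivity, the different of $E_m/E$ has valuation at least $m - 1 - \delta$. Therefore the sum has valuation at least $m - 2 - \delta$.
\end{proof}

\begin{rk}
\label{rem:lie}
The analogue in characteristic $p$ is false. Let $P = \mathbb F_p[[t]]$, and let $V$ be the sum, over $i \ge 0$, of the $p - 1$ non-trivial characters that depend only on the coefficient of $t^i$. Then $V$ is admissible and defined over $\Q$, but $\dim V^{t^n P} = n(p - 1)$ has no limit.
\end{rk}

\section{Reductive groups}

\subsection{Definitions and notation}

Let
\begin{itemize}
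\item $F$ be the fraction field of $\OO$, of arbitrary characteristic,
\item $\bG$ a connected reductive $F$-group, and $G = \bG(F)$,
\item $\mathbf A$ the maximal split central torus of $\bG$, and $A = \mathbf A(F)$,
\item $G^1$ the common kernel of the absolute values of the $F$-rational characters of $\bG$,
\item $\BB$ the reduced Bruhat--Tits building of $G$, of dimension $r$,
\item $G_\sigma$ the stabiliser in $G$ of a facet $\sigma$ of $\BB$, and
\item $\varepsilon_\sigma : G_\sigma \to \{\pm1\}$ its action on the orientations of $\sigma$.
\end{itemize}
The groups $G_\sigma/A$ and $G_\sigma \cap G^1$ are compact, and every subgroup that is compact modulo the centre stabilises a facet. We refer to \cite{tits} for standard facts about $\BB$.

\begin{dn}
For a facet $x$, let $\GG_x$ be the associated parahoric group scheme, a smooth affine $\OO$-model of $\bG$ (see \cite[\S5.2]{bruhat-tits}). For $n \ge 1$, let $K_n = K_{x, n}$ be the kernel of $\GG_x(\OO) \to \GG_x(\OO/\varpi^n)$. Let $\Sigma_n = \Sigma_{x, n}$ be the set of facets fixed pointwise by $K_n$.
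\end{dn}

\begin{rk}
\label{rem:module}
The $K_n$ are pro-$p$ groups that form a neighbourhood basis at $1$. Let $\mathfrak a$ be the augmentation ideal of $\OO[\GG_x]$. For $1 \le t \le n \le 2t$, evaluation of functions gives an isomorphism
$$
K_t/K_n \cong \Hom_\OO(\mathfrak a/\mathfrak a^2, \varpi^t\OO/\varpi^n\OO),
$$
which makes $K_t/K_n$ an $\OO$-module. Conjugation by an element of $G_x$ extends to an automorphism of $\GG_x$ (see \cite[\S1.7]{bruhat-tits}). Thus $G_x$ normalises each $K_n$, and acts $\OO$-linearly on $K_t/K_n$.
\end{rk}

\begin{rk}
\label{rem:exhaust}
Since $K_n$ preserves types, its fixed-point set is the convex subcomplex $\Sigma_n$. This subcomplex is $G_x$-stable. Its intersection with an apartment containing $x$ is bounded, because $K_n$ meets every root group non-trivially. The $\GG_x(\OO)$-translates of that apartment cover $\BB$, so $\Sigma_n$ is finite. The $\Sigma_n$ increase, and exhaust $\BB$.
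\end{rk}

For each integer $e \ge 0$, Schneider and Stuhler define compact open subgroups $U_\sigma^{(e)} \subseteq G_\sigma$ such that $gU_\sigma^{(e)}g\inv = U_{g\sigma}^{(e)}$ (see \cite[\S I.2]{schneider-stuhler}). For fixed $\sigma$, these decrease with $e$ and form a neighbourhood basis at $1$.

\begin{dn}
An admissible representation $(\pi, V)$ of $G$ \emph{has level $e$} if $V$ is the sum of the spaces $V^{U_y^{(e)}}$ over the vertices $y$ of $\BB$. In this case, put $V_\sigma = V^{U_\sigma^{(e)}}$. For a subcomplex $\Sigma$, let $V(\Sigma)$ be the sum of the $V_y$ over the vertices $y$ of $\Sigma$.
\end{dn}

A representation of finite length has level $e$ for all large $e$. The following is Theorem 2.4 of \cite{ms:resolutions}, applied to the idempotents of the groups $U_\sigma^{(e)}$.

\begin{thm}[Meyer--Solleveld]
\label{thm:ms}
If $V$ has level $e$ and $\Sigma$ is a convex subcomplex of $\BB$, then the complex of oriented cellular chains of $\Sigma$ with coefficients $\sigma \mapsto V_\sigma$ is a resolution of $V(\Sigma)$.
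\end{thm}

\subsection{Scaling in congruence subgroups}

We now verify the last hypothesis of Proposition \ref{prop:clifford}. It is essential that the constant not depend on the distance between the two facets.

\begin{lm}
\label{lem:scale}
For each $e$, there is an integer $c = c(\bG, e) \ge 1$ with the following property. Let $x$ and $\sigma$ be facets, $1 \le t \le n \le 2t$, and $\lambda \in \varpi^c\OO$. Then multiplication by $\lambda$ on $K_{x, t}/K_{x, n}$ carries the image of $K_{x, t} \cap G_\sigma$ into the image of $K_{x, t} \cap U_\sigma^{(e)}$.
\end{lm}

\begin{proof}
There are finitely many $G$-orbits of facets, so it suffices to treat one $x$. Let $\mathbf S$ be a maximal split torus whose apartment contains $x$. It extends to a split $\OO$-torus in $\GG_x$ (see \cite[\S3.5]{tits}). Conjugation by this torus grades $\OO[\GG_x]$ by the character lattice of $\mathbf S$, and $\mathfrak a$ is a graded ideal. Choose homogeneous $f_1, \dotsc, f_d \in \mathfrak a$ lifting a basis of $\mathfrak a/\mathfrak a^2$. Denote their weights by $\chi_i$, so that $f_i(aga\inv) = \chi_i(a)f_i(g)$ for $a \in \mathbf S(F)$ and $g \in G$. Put
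$$
\varphi = (f_1, \dotsc, f_d) : G \to F^d,
$$
and let $a \in \mathbf S(F)$ act on $F^d$ by $a \cdot v = (\chi_i(a)v_i)_i$.

By smoothness, the $\mathfrak a$-adic completion of $\OO[\GG_x]$ is $\OO[[f_1, \dotsc, f_d]]$. Hence $\varphi$ restricts to a bijection $K_1 \to \varpi\OO^d$. It takes $K_t$ onto $\varpi^t\OO^d$, and induces the isomorphism of Remark \ref{rem:module}. Let $\eta$ be its inverse. We claim that
\begin{equation}
\tag{$**$}
\eta(a \cdot v) = a\,\eta(v)\,a\inv
\quad\text{whenever $v$ and $a \cdot v$ both lie in $\varpi\OO^d$.}
\end{equation}
Indeed, let $f \in \OO[\GG_x]$ have weight $\chi$. The monomials in the $f_i$ of degree less than $N$ form a homogeneous basis of $\OO[\GG_x]/\mathfrak a^N$, so only monomials of weight $\chi$ occur in the power series of $f$. This series converges at $v$ and at $a \cdot v$, and gives
$$
f(\eta(a \cdot v)) = \chi(a)f(\eta(v)) = f(a\,\eta(v)\,a\inv).
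$$
Homogeneous functions separate the points of $G$, so ($**$) follows.

Choose a finite set $\mathcal T$ of representatives for the $\mathbf S(F)$-orbits of facets in the apartment of $\mathbf S$. Choose integers $b \ge 0$ and $b' \ge 1$ such that
$$
\varphi(G_\tau \cap G^1) \subseteq \varpi^{-b}\OO^d
\quad\text{and}\quad
K_{b'} \subseteq U_\tau^{(e)}
\qquad\text{for all $\tau \in \mathcal T$.}
$$
We show that $c = b + b'$ works. After conjugating by $\GG_x(\OO)$, we can assume that $\sigma = a\tau$, with $a \in \mathbf S(F)$ and $\tau \in \mathcal T$. Let $k \in K_t \cap G_\sigma$. Then $a\inv ka \in G_\tau \cap G^1$, so $v := \lambda\varphi(a\inv ka)$ lies in $\varpi^{b'}\OO^d$. Also, $a \cdot v = \lambda\varphi(k)$ lies in $\varpi^t\OO^d$. Thus $k' := \eta(a \cdot v)$ lies in $K_t$, and its class modulo $K_n$ is $\lambda$ times that of $k$. By ($**$), $k' \in aK_{b'}a\inv \subseteq U_\sigma^{(e)}$.
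\end{proof}

\subsection{Congruences for traces}

From now on, $c$ denotes the constant $c(\bG, e)$ of Lemma \ref{lem:scale}.

\begin{dn}
A \emph{system of level $e$} is a representation $M = \bigoplus_\sigma M_\sigma$ of $G$, the sum taken over all facets, such that
\begin{itemize}
\item each $M_\sigma$ is finite-dimensional, and $gM_\sigma = M_{g\sigma}$ for $g \in G$,
\item $U_\sigma^{(e)}$ acts trivially on $M_\sigma$, and
\item every element of $G_\sigma$ acts on $M_\sigma$ with finite order.
\end{itemize}
For a set $\Sigma$ of facets, put $M_\Sigma = \bigoplus_{\sigma \in \Sigma} M_\sigma$.
\end{dn}

\begin{pn}
\label{prop:system}
Let $M$ be a system of level $e$, $x$ a facet, and $\Sigma$ a finite $G_x$-stable set of facets. For all $\gamma \in G_x$ and $n \ge 1$,
$$
\tr(\gamma \mid M_\Sigma) \equiv \tr(\gamma \mid M_\Sigma^{K_n}) \pmod{q^{n/2 - c}}.
$$
\end{pn}

\begin{proof}
Since $K_n$ acts trivially on $M_\Sigma$ for large $n$, and $\lfloor n'/2\rfloor \ge n/2$ for $n' > n$, it suffices to show that
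$$
\tr(\gamma \mid M_\Sigma^{K_n}) \equiv \tr(\gamma \mid M_\Sigma^{K_{n - 1}}) \pmod{q^{m - c}}
$$
for $n \ge 2$, where $m = \lfloor n/2\rfloor$. Both traces are algebraic integers, so this is clear if $m < c$. Assume that $m \ge c$ and, by additivity, that $\Sigma$ is the $G_x$-orbit of a single facet $\sigma$.

Put $t = n - m$, $P = G_x/K_n$, and $L = K_t/K_n$, and let $H$ be the image of $G_x \cap G_\sigma$ in $P$. Then
$$
M_\Sigma^{K_n} \cong \Ind_H^P\bigl(M_\sigma^{K_n \cap G_\sigma}\bigr).
$$
By Remark \ref{rem:module}, $\varpi^m$ annihilates $L$, and $\varpi^{m - 1}L = K_{n - 1}/K_n$. The group $L \cap H$ is the image of $K_t \cap G_\sigma$. By Lemma \ref{lem:scale}, multiplication by an element of $\varpi^c\OO$ carries it into the image of $K_t \cap U_\sigma^{(e)}$, which lies in $H$ and acts trivially. Now apply Proposition \ref{prop:clifford}.
\end{proof}

For example, the number of vertices of $\Sigma$ fixed by $\gamma$ depends, modulo $q^{n/2 - c}$, only on $\gamma K_n$, however large $\Sigma$ may be.

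\begin{thm}
\label{thm:congruence}
Suppose that
\begin{itemize}
\item $(\pi, V)$ is an admissible representation of level $e$,
\item $A$ acts on $V$ by a character of finite order, and
\item $x$ is a facet, $\gamma \in G_x$, and $n \ge 1$.
\end{itemize}
Then the following congruences hold modulo $q^{n/2 - c}$.
\begin{enumerate}
\item $\tr(\gamma \mid V^{K_n}) \equiv \tr(\gamma \mid V(\Sigma_j))$ for all sufficiently large $j$.
\item $\tr(\gamma \mid V^{K_n}) \equiv \tr(\gamma \mid V^{K_{n'}})$ for all $n' \ge n$.
\item If $\gamma$ and $\gamma' \in \gamma K_n$ are regular semisimple, then
$$
\Theta_\pi(\gamma) \equiv \tr(\gamma \mid V^{K_n}) \equiv \Theta_\pi(\gamma').
$$
\end{enumerate}
\end{thm}

\begin{proof}
Let $M^i$ be the space of oriented $i$-chains of $\BB$ with coefficients $\sigma \mapsto V_\sigma$. Thus $M^i_\sigma$ is the representation $V_\sigma \otimes \varepsilon_\sigma$ of $G_\sigma$ if $\dim\sigma = i$, and is $0$ otherwise. Since $G_\sigma/AU_\sigma^{(e)}$ is finite, $M^i$ is a system of level $e$. By Theorem \ref{thm:ms} and Remark \ref{rem:exhaust}, there is an exact sequence
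$$
0 \to M^r_{\Sigma_j} \to \dotsb \to M^0_{\Sigma_j} \to V(\Sigma_j) \to 0
$$
of finite-dimensional smooth representations of $G_x$. It stays exact when we take $K_n$-invariants, so Proposition \ref{prop:system} gives
$$
\tr(\gamma \mid V(\Sigma_j)) \equiv \tr(\gamma \mid V(\Sigma_j)^{K_n}) \pmod{q^{n/2 - c}}.
$$
The spaces $V(\Sigma_j)$ exhaust $V$, and $V^{K_n}$ is finite-dimensional. Therefore $V(\Sigma_j)^{K_n} = V^{K_n}$ for large $j$. This proves (1). Applying (1) to $n$ and to $n'$ gives (2).

If $\gamma$ is regular semisimple and $n'$ is large, then the distribution character of $\pi$ is given on $\gamma K_{n'}$ by the constant $\Theta_\pi(\gamma)$. Hence $\tr(\gamma \mid V^{K_{n'}}) = \Theta_\pi(\gamma)$. The same holds for $\gamma'$. Since $\gamma$ and $\gamma'$ have the same action on $V^{K_n}$, (3) follows from (2).
\end{proof}

\begin{rk}
\label{rem:sharp}
The factor $1/2$ cannot be increased. Let $p$ be odd, $G = \mathrm{SL}_2(F)$, $G_x = \mathrm{SL}_2(\OO)$, and $V = C^\infty(\mathbb P^1(F))$. For $j \ge 1$, put
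$$
\gamma_j = \begin{pmatrix} 1 & 1 \\ b_j & 1 + b_j \end{pmatrix},
\quad\text{where}\quad b_j = \frac{\varpi^{2j}}{1 + \varpi^j}.
$$
The eigenvalues of $\gamma_j$ are $(1 + \varpi^j)^{\pm1}$, so the formula for a principal-series character gives $\Theta_\pi(\gamma_j) = 2q^j$. Thus $\gamma_{j + 1} \in \gamma_jK_{2j}$, whereas $\Theta_\pi(\gamma_{j + 1}) - \Theta_\pi(\gamma_j) = 2(q - 1)q^j$.
\end{rk}

\subsection{Existence of continuous extensions}

The congruence controls elements that are compact modulo the centre. Jacquet modules account for all the others.

\begin{thm}
\label{thm:main}
Let $(\pi, V)$ be a smooth representation of $G$ of finite length. Then $\Theta_\pi$ extends uniquely to a $p$-adically continuous function on $G$. The extension, again denoted by $\Theta_\pi$, is a class function. If $\gamma$ stabilises the facet $x$, then
$$
\Theta_\pi(\gamma) = \lim_{n \to \infty} \tr(\gamma \mid V^{K_{x, n}}),
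$$
and the convergence is uniform on compact subsets of $G_x$.
\end{thm}

\begin{proof}
The regular semisimple set is dense in $G$. Thus a continuous extension to an open subset is unique if it exists, such extensions glue, and an extension to $G$ is a class function. It remains to construct one near each element.

First we work on the open subgroup $G_x$. Traces are additive in exact sequences, so assume that $\pi$ is irreducible. There is an unramified character $\chi$ of $G$ such that $A$ acts on $\pi \otimes \chi$ by a character of finite order. Twisting multiplies every trace in question by the locally constant function $\chi$, so we can assume that Theorem \ref{thm:congruence} applies to $\pi$. By part (2) of that theorem, the locally constant functions $\gamma \mapsto \tr(\gamma \mid V^{K_n})$ are uniformly Cauchy on $G_x$. Their limit is continuous. At a regular semisimple $\gamma$, they are eventually equal to $\Theta_\pi(\gamma)$.

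Now let $g \in G$ be arbitrary. We use two known facts.
\begin{itemize}
\item The set $Q_g$ of $h \in G$ for which $\{g^nhg^{-n} : n \ge 0\}$ is bounded is a parabolic subgroup. Its Lie algebra is the sum of the generalised eigenspaces of $\Ad(g)$ for eigenvalues of absolute value at most $1$. The group $L_g = Q_g \cap Q_{g\inv}$ is a Levi component, and $g$ is compact modulo the centre of $L_g$ (see \cite[Proposition 2.3]{ms:characters} and its proof). Let $N_g$ be the unipotent radical of $Q_g$.
\item If $l$ is regular semisimple, then $\Theta_\pi(l)$ is the value at $l$ of the character of the unnormalised Jacquet module $\pi_{N_l}$, a finite-length representation of $L_l$ (see \cite{casselman} and \cite[\S7]{ms:characters}).
\end{itemize}
Put $L = L_g$ and $N = N_g$. Since $1 - \Ad(g)$ is invertible on $\Lie(G)/\Lie(L)$, the map $(h, l) \mapsto hlh\inv$ from $G \times L$ to $G$ is submersive at $(1, g)$. Hence there are a neighbourhood $\mathcal U$ of $g$ and a continuous map $l : \mathcal U \to L$ such that $l(g) = g$ and $l(\gamma)$ is conjugate to $\gamma$ for all $\gamma \in \mathcal U$.

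Absolute values of eigenvalues are locally constant. Thus, after shrinking $\mathcal U$, we have $L_{l(\gamma)} = L$ and $N_{l(\gamma)} = N$ on $\mathcal U$. After shrinking it again, $l(\mathcal U)$ stabilises a facet of the reduced building of $L$. For regular semisimple $\gamma \in \mathcal U$, we obtain
$$
\Theta_\pi(\gamma) = \Theta_{\pi_N}(l(\gamma)).
$$
By the case already treated, applied to $L$, the right-hand side extends continuously to $\mathcal U$.
\end{proof}

Recall from Propositions 1.7 and 1.8 of \cite{spice} that an element $\gamma$ of a compact subgroup of $G$ is uniquely a commuting product $\gamma\tsemi\gamma\tunip$, where $\gamma\tsemi$ has finite, prime-to-$p$ order and $\gamma\tunip^{p^n} \to 1$. Both factors lie in the closure of the group generated by $\gamma$.

\begin{cor}
\label{cor:brauer}
If $\pi$ has finite length and $\gamma \in G$ is compact, then
$$
|\Theta_\pi(\gamma)|_p \le 1
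\quad\text{and}\quad
|\Theta_\pi(\gamma) - \Theta_\pi(\gamma\tsemi)|_p < 1.
$$
\end{cor}

\begin{proof}
Choose a facet $x$ stabilised by $\gamma$, hence by both of its parts. They act on $V^{K_n}$ as commuting operators of finite order, and the order of $\gamma\tunip$ is a power of $p$. A $p$-power root of unity $\zeta$ satisfies $|\zeta - 1|_p < 1$. By simultaneous diagonalisation, both assertions hold for the character of $V^{K_n}$. The valuation ring of $\C_p$ and its maximal ideal are closed, so we may pass to the limit.
\end{proof}

\subsection{Euler--Poincar\'e measures}

To compute the extension at a singular element, we must count infinitely many facets. The next lemma says that such counts converge, and that the Euler--Poincar\'e measure is the invariant measure of $p$-adic total mass $1$. It is a $p$-adic reading of Serre's formula for that measure in terms of the Poincar\'e series of the affine Weyl group (see \cite[\S3.4]{serre}).

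Let $\bH$ be a connected reductive $F$-group whose maximal split central torus is $\mathbf A$, and put $H = \bH(F)$. Call a subgroup $J \subseteq H$ \emph{small} if it is open, contains $A$, and is compact modulo $A$.

\begin{dn}
The \emph{Euler--Poincar\'e measure} is the invariant signed measure $\mu_H$ on $H/A$ such that
$$
\sum_\tau (-1)^{\dim\tau}\mu_H(H_\tau/A)\inv = 1,
$$
where $\tau$ runs over representatives for the $H$-orbits of facets in the reduced building of $H$.
\end{dn}

By \cite[\S\S3.3--3.4]{serre}, this measure exists, and $(-1)^r\mu_G$ is positive. It gives non-zero rational volumes to compact open subgroups.

\begin{lm}
\label{lem:volume}
Let $J$ and $J'$ be small subgroups of $H$. Let $Y_1 \subseteq Y_2 \subseteq \dotsb$ be finite $J$-stable sets with union $H/J'$. Then
$$
\lim_{j \to \infty} |Y_j| = \mu_H(J'/A)\inv.
$$
\end{lm}

\begin{proof}
Put $\nu = |\mu_H|$. We first show that only finitely many double cosets $JhJ'/A$ have measure below any given bound. Suppose that $J_0$ is a small subgroup of index at most $N$ in both $J$ and $J'$. Then each $(J, J')$-double coset is the union of at most $N^2$ double cosets of $J_0$, each of at least $N^{-2}$ times its measure. Thus the assertion is independent of $J$ and $J'$. Take both to be $IA$, with $I$ an Iwahori subgroup. The double cosets of $I$ are indexed by the elements $w$ of the extended affine Weyl group, and $|IwI/I| \ge q^{\ell(w)}$. Since the centre of $H$ is compact modulo $A$, only finitely many $w$ modulo $A$ have a given length. This proves the assertion.

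The size of a $J$-orbit in $H/J'$ is the index of an open subgroup of $J/A$. Since $J/A$ has an open pro-$p$ subgroup, the prime-to-$p$ parts of these indices are bounded. By the previous paragraph, each power of $p$ divides all but finitely many of the orbit sizes. Hence
$$
v = \sum_{h \in J\backslash H/J'} \mu_H(JhJ'/A)
$$
converges unconditionally in $\Q_p$. Regrouping the terms shows that $v$ does not change when $J$ and $J'$ are shrunk, so it is independent of them. We have $\lim |Y_j| = v/\mu_H(J'/A)$.

It remains to show that $v = 1$. Apply the last formula to the intersections of each $H$-orbit of facets with the subcomplexes of Remark \ref{rem:exhaust}, formed for $H$. These subcomplexes are convex, so have Euler characteristic $1$. In the limit, we obtain
$1 = v\sum_\tau (-1)^{\dim\tau}\mu_H(H_\tau/A)\inv = v$.
\end{proof}

\subsection{Values at singular elements}

\begin{dn}
A semisimple element $s \in G$, not necessarily regular, is \emph{elliptic} if $\mathbf A$ is the maximal split central torus of its connected centraliser. We write $H_s$ for the group of $F$-points of that connected centraliser, and $\mu_s$ for the Euler--Poincar\'e measure on $H_s/A$.
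\end{dn}

An elliptic element $s$ lies in the centre of $H_s$. It is therefore compact modulo $A$, and stabilises a facet.

\begin{lm}
\label{lem:elliptic}
Let $s \in G_x$ be elliptic. Then $H_s$ has finitely many orbits on the set of $s$-stable facets. If $\mathcal R_s$ is a set of representatives, then, for every system $M$,
$$
\lim_{j \to \infty} \tr(s \mid M_{\Sigma_j})
= \sum_{\sigma \in \mathcal R_s} \frac{\tr(s \mid M_\sigma)}{\mu_s((H_s \cap G_\sigma)/A)}.
$$
\end{lm}

\begin{proof}
The geometric conjugacy class of $s$ is closed, and its orbit map is separable (see \cite[\S\S9.1--9.2]{borel}). Thus the $G$-orbits in its set of $F$-points are open, hence also closed, and $g \mapsto g\inv sg$ is a proper map $H_s\backslash G \to G$. Its image lies in $sG^1$, which has compact intersection with each $G_\sigma$. So, for fixed $\sigma$, the elements $g$ such that $s$ stabilises $g\sigma$ form finitely many $(H_s, G_\sigma)$-double cosets. This proves the first assertion.

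Now $\tr(s \mid M_{\Sigma_j})$ is the sum of $\tr(s \mid M_\sigma)$ over the $s$-stable $\sigma \in \Sigma_j$, and the summand is constant on $H_s$-orbits. For $\sigma \in \mathcal R_s$, apply Lemma \ref{lem:volume} with $J = H_s \cap G_x$, $J' = H_s \cap G_\sigma$, and $Y_j = H_s\sigma \cap \Sigma_j$.
\end{proof}

\begin{thm}
\label{thm:values}
If $(\pi, V)$ is irreducible of level $e$, and $s$ is elliptic, then
$$
\Theta_\pi(s) = \sum_{\sigma \in \mathcal R_s} (-1)^{\dim\sigma}\,
\frac{\varepsilon_\sigma(s)\tr(s \mid V_\sigma)}{\mu_s((H_s \cap G_\sigma)/A)}.
$$
In particular, $\Theta_\pi(s)$ is independent of the isomorphism $\C \cong \C_p$.
\end{thm}

\begin{proof}
Twisting by an unramified character $\chi$ multiplies both sides by $\chi(s)$, so assume that Theorem \ref{thm:congruence} applies. By part (1) of that theorem and Theorem \ref{thm:main},
$$
\Theta_\pi(s) = \lim_{j \to \infty} \tr(s \mid V(\Sigma_j))
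= \lim_{j \to \infty} \sum_i (-1)^i\tr(s \mid M^i_{\Sigma_j}),
$$
where $M^i$ is again the system of oriented $i$-chains. Now use Lemma \ref{lem:elliptic}.
\end{proof}

\begin{rk}
For regular $s$, this is the character formula of \cite[\S III.4]{schneider-stuhler}. If $s$ has finite, prime-to-$p$ order, as in Corollary \ref{cor:brauer}, then Proposition 2.33 of \cite{spice} identifies the $s$-stable facets as those that meet the building of its centraliser.
\end{rk}

By a \emph{discrete-series representation}, we mean an irreducible unitary representation that is square-integrable modulo the centre. Let $\deg(\pi)$ be its formal degree with respect to $|\mu_G|$.

\begin{cor}
\label{cor:discrete}
Let $(\pi, V)$ be a discrete-series representation.
\begin{enumerate}
\item For every sequence of regular semisimple elements $\gamma_j \to 1$,
$$
\lim_{j \to \infty} \Theta_\pi(\gamma_j) = \lim_{n \to \infty} \dim V^{K_n} = (-1)^r\deg(\pi).
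$$
\item The character $\Theta_\pi$ has no zeros in some conjugation-invariant neighbourhood of $1$.
\item If $\gamma$ is topologically unipotent, then $|\Theta_\pi(\gamma) - (-1)^r\deg(\pi)|_p < 1$.
\end{enumerate}
\end{cor}

\begin{proof}
For a Haar measure $\nu$ on $G/A$ and large $e$, the formal degree of $\pi$ with respect to $\nu$ is
$\sum_{\sigma \in \mathcal R_1} (-1)^{\dim\sigma}\dim V_\sigma/\nu(G_\sigma/A)$.
This formula is due to Schneider and Stuhler \cite[\S III.4]{schneider-stuhler}, and is proven in full generality by Meyer \cite{meyer}. Comparing it with Theorem \ref{thm:values} gives $\Theta_\pi(1) = (-1)^r\deg(\pi) \ne 0$. Now (1) and (2) follow from Theorem \ref{thm:main}, and (3) from Corollary \ref{cor:brauer}.
\end{proof}

\begin{rk}
By (3), if $\deg(\pi)$ is a $p$-adic unit, then $\Theta_\pi$ vanishes at no topologically unipotent element. For example, let $\bG$ be semisimple and simply connected, and $I$ an Iwahori subgroup with pro-unipotent radical $I^+$. By Lemma \ref{lem:volume}, $\mu_G(I)\inv = \sum_w |IwI/I|$ lies in $1 + q\Z_p$. Suppose that $\pi$ is irreducible and compactly induced from a representation $\rho$ of a compact group $J \supseteq I^+$. Then $I^+$ is a Sylow pro-$p$ subgroup of $J$, and $\deg(\pi) = \dim\rho/|\mu_G|(J)$. This is a unit whenever $p \nmid \dim\rho$. That covers all simple supercuspidal representations, and all depth-zero supercuspidal representations arising from irreducible Deligne--Lusztig representations.
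\end{rk}

Suppose for the moment that $F$ has characteristic $0$. For semisimple $s \in G$, Theorem 16.2 of \cite{hc:queens} gives an expansion
$$
\Theta_\pi(s\exp X) = \sum_{\mathfrak o} c_{\mathfrak o}(\pi, s)\,\hat\mu_{\mathfrak o}(X)
$$
for small regular semisimple $X$ in the Lie algebra of the centraliser of $s$. Here $\hat\mu_{\mathfrak o}$ is the Fourier transform of the invariant measure on the nilpotent orbit $\mathfrak o$, and we take $\hat\mu_{\{0\}} = 1$.

\begin{pn}
\label{prop:char-0}
Suppose that $F$ has characteristic $0$, $\pi$ is irreducible, and $\gamma \in G$ has (ordinary) semisimple part $s$. Then $\Theta_\pi(\gamma) = c_{\{0\}}(\pi, s)$.
\end{pn}

\begin{proof}
By the Jacobson--Morozov theorem for the centraliser of $s$, the closure of the $G$-conjugacy class of $\gamma$ contains $s$. Hence $\Theta_\pi(\gamma) = \Theta_\pi(s)$. By homogeneity (see \cite[\S3.1]{hc:queens}), $\hat\mu_{\mathfrak o}(\varpi^{2j}X) = q^{j\dim\mathfrak o}\hat\mu_{\mathfrak o}(X)$. For fixed $X$ and $\mathfrak o \ne \{0\}$, this tends to $0$ as $j \to \infty$. Thus $\Theta_\pi(s) = \lim \Theta_\pi(s\exp\varpi^{2j}X) = c_{\{0\}}(\pi, s)$.
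\end{proof}

\subsection{Orbital integrals}

The same congruences apply to the geometric side of harmonic analysis. For $f \in C_c^\infty(G/A)$ and elliptic $s \in G$, put
$$
O_s(f) = \int_{H_s\backslash G} f(g\inv sg)\,\frac{d\mu_G}{d\mu_s}.
$$

\begin{thm}
\label{thm:orbital}
The function $s \mapsto O_s(f)$ is $p$-adically continuous on the set of all elliptic semisimple elements of $G$. In particular, $O_{\gamma_j}(f) \to f(1)$ for every sequence of regular elliptic elements $\gamma_j \to 1$.
\end{thm}

\begin{proof}
The union of the groups $G_\sigma$ is open and contains all elliptic elements. It is also closed, being the set of $g$ for which the characteristic polynomial of $\Ad(g)$ has coefficients in $\OO$. By linearity, we can therefore assume that $f$ is supported in a single $G_\sigma$. Averaging over conjugation by $G_\sigma/A$ does not change orbital integrals. It turns $f$ into a class function on the finite group $G_\sigma/AU_\sigma^{(e)}$, for some $e$. By linearity again, we can assume that $f$ is the character of a representation $\rho$ of that finite group, extended by $0$.

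Let $M$ be the representation of $G$ compactly induced from $\rho$. It is a system of level $e$, with $M_\tau = 0$ unless $\tau \in G\sigma$. Let $s \in G_x$ be elliptic. Splitting the integral into $(H_s, G_\sigma)$-double cosets and applying Lemma \ref{lem:elliptic}, we find that
$$
\frac{O_s(f)}{\mu_G(G_\sigma/A)}
= \sum_{\tau \in \mathcal R_s} \frac{\tr(s \mid M_\tau)}{\mu_s((H_s \cap G_\tau)/A)}
= \lim_{j \to \infty} \tr(s \mid M_{\Sigma_j}).
$$
If $s' \in sK_n$ is also elliptic, then the same formula holds for $s'$. By Proposition \ref{prop:system}, $\tr(s \mid M_{\Sigma_j}) \equiv \tr(s' \mid M_{\Sigma_j}) \pmod{q^{n/2 - c}}$ for every $j$. Therefore
$$
|O_s(f) - O_{s'}(f)|_p \le |\mu_G(G_\sigma/A)|_p\,|q|_p^{n/2 - c},
$$
which proves continuity. The last assertion follows since $O_1(f) = f(1)$.
\end{proof}

\end{document}
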